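\documentclass[11pt,oneside]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}
\theoremstyle{plain}
\newtheorem{prop}{Proposition}[section]
\newtheorem{teo}[prop]{Theorem}
\newtheorem{lem}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}
\newtheorem{defn}[prop]{Definition}
\newtheorem*{teoA}{Theorem 5.1}
\newtheorem*{teoB}{Theorem 6.3}
\theoremstyle{remark}
\newtheorem{oss}[prop]{Remark}
\newtheorem{es}[prop]{Example}
\newcommand{\Mb}{\overline{M}}
\newcommand{\MM}{\overline{\mathcal{M}}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\II}{\mathcal{I}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\End}{\mathcal{E}nd}

\title{K3 surfaces, scrolls and the log canonical models of $\overline{M}_g$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
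\noindent The Hassett--Keel program predicts that the log canonical models $\Mb_g(\alpha)$, and in the end the canonical model of $\Mb_g$, are moduli spaces of curves. We show that this prediction fails. The canonical model of $\Mb_{23}$ is not the moduli space of any stack of polarized curves containing the irreducible stable curves on which the canonical map is defined, whatever singularities are allowed. For every even $g\geq 8$, the same holds for $\Mb_g(\alpha)$ on a whole interval of values of $\alpha$. The obstruction comes from linear systems on K3 surfaces and on scrolls. We also show that for $g\geq 13$ the locus of K3 sections is, near a general K3 linear system, the centre of a standard flip. The universal curve flips with it, and its new fibres are the K3 surfaces themselves.
\end{abstract}

\section{Introduction}

Rational curves drive the Minimal Model Program, since they are contracted when the adjoint divisor becomes trivial on them. On the moduli stack $\MM_g$ of stable curves, the program produces the \emph{log canonical models}
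$$\Mb_g(\alpha)=\operatorname{Proj}\bigoplus_{m}H^0\big(\MM_g,m(K_{\MM_g}+\alpha\delta)\big),\qquad \alpha\in[0,1]\cap\mathbb{Q}.$$
One has $\Mb_g(1)=\Mb_g$. When $\Mb_g$ is of general type, $\Mb_g(0)$ is its canonical model.

The \emph{Hassett--Keel program} aims at a modular description of the canonical model, obtained by lowering $\alpha$ and identifying each $\Mb_g(\alpha)$ with a moduli space of curves. Its first steps replace elliptic tails by cusps, elliptic bridges by tacnodes, and certain tails of genus two by ramphoid cusps (\cite{HH1}, \cite{HH2}, \cite{AFSW}). The expectation that every step has this form, possibly with non-reduced curves, is the \emph{modularity principle} of Alper, Fedorchuk and Smyth \cite{AFS}.

We call $\Mb_g(\alpha)$ \emph{modular} if it is the good moduli space of a stack which carries a flat polarized family of one-dimensional schemes, and which receives the irreducible stable curves outside the stable base locus of $K_{\MM_g}+\alpha\delta$ (Definition \ref{modular}). The fibres need not be reduced or Gorenstein.

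Our starting point is the work of Benzo \cite{Be} on pencils on K3 surfaces. For a general such pencil and $g\geq 13$, he shows that the tangent bundle of $\MM_g$ pulls back to
\begin{equation}\label{benzo}
\OO(2)\oplus\OO(1)^{\oplus g-1}\oplus\OO^{\oplus 19}\oplus\OO(-1)^{\oplus 2g-22}.
\end{equation}
This is the splitting type of a line in the centre of a standard flip, and its degree is $23-g$. We ask what the Hassett--Keel program does when it meets rational curves of this kind. The answer is that it stops parameterizing curves.

\begin{teoA}
The model $\Mb_g(\alpha)$ is not modular in the following cases:
\begin{itemize}
\item[(i)] $3\leq g\leq 23$, $g+1$ is composite and $\alpha=\frac{23-g}{6g+18}$;
\item[(ii)] $g\geq 8$ is even and $\frac{g+12}{7g+6}-\epsilon_g<\alpha\leq\frac{g+12}{7g+6}$, for some $\epsilon_g>0$.
\end{itemize}
In particular, the canonical model of $\Mb_{23}$ is not modular.
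\end{teoA}

Recall that $\Mb_{23}$ is of general type \cite{FJP}. The models in (ii) are also birational to $\Mb_g$.

The proof compares two properties of the bundles $\EE_n$ of $n$-differentials, for $n$ large. On a stack of curves with a good moduli space, $\EE_n$ decomposes along each fibre of the map to the moduli space. On a very ample linear system with ample adjoint bundle, $\EE_n$ is simple. So such a linear system cannot be contracted. To cross the wall in (ii) we construct new sections, whose leading term along the trigonal locus is a power of a resultant.

In the last section we describe what takes the place of the curves. For a polarized K3 surface $(S,L)$ put $W=H^2(T_S\otimes L^{-1})$.

\begin{teoB}
Let $(S,L)$ be a general primitively polarized K3 surface of genus $g\geq 13$, and let $f^-:\mathcal{C}^-\to N^-$ be the universal deformation of the family of curves over $|L|\cong\PP^g$. There is a standard flip $N^-\dashrightarrow N^+$ which replaces $|L|$ by $\PP(W)\cong\PP^{2g-23}$, and $f^-$ is transformed into a proper map of manifolds $f^+:\mathcal{C}^+\to N^+$. For every $[\xi]\in\PP(W)$:
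\begin{itemize}
\item[(i)] the fibre of $f^+$ over $[\xi]$ is $S$;
\item[(ii)] along this fibre $df^+$ has kernel $T_S$ and cokernel $L$, and its class in $\operatorname{Ext}^2(L,T_S)=W$ is a nonzero multiple of $\xi$;
\item[(iii)] no flat proper family of curves near $[\xi]$ agrees with $f^+$ outside the flipped locus.
\end{itemize}
\end{teoB}

The numerical position of both walls is known. K3 pencils are disjoint from the Brill--Noether divisors (\cite{La}, \cite{FP}). Fedorchuk and Jensen \cite{FJ} observed that, in even genus, the quotient of the space of second Hilbert points contracts the trigonal locus to the point of the balanced scroll. Thus surfaces already appear in some particular GIT constructions. Theorem \ref{main} shows that no other choice of polarized curves avoids them.

We do not decide whether the canonical model is modular for $g\neq 23$, and Theorem \ref{main} does not cover odd $g\geq 25$. Theorem \ref{flip} is local along the K3 locus: we do not claim that $N^+$ is an open subset of some $\Mb_g(\alpha)$.

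\section{Background material}

We work over $\CC$ and assume $g\geq 3$. Projective spaces parameterize lines.

\subsection{Log canonical models and good moduli spaces}

Let $\EE_n$ be the bundle on $\MM_g$ with fibre $H^0(C,\omega_C^n)$ and let $\lambda=\det\EE_1$. By \cite{HM},
$$\det\EE_2=13\lambda-\delta,\qquad K_{\MM_g}=13\lambda-2\delta .$$
Hence $K_{\MM_g}+\alpha\delta$ is a positive multiple of $s\lambda-\delta$, where $s=13/(2-\alpha)$.

Let $\mathcal{V}_\alpha\subset\MM_g$ be the open substack of irreducible curves at which some section of a positive multiple of $K_{\MM_g}+\alpha\delta$ is nonzero. There is a natural morphism $\varphi:\mathcal{V}_\alpha\to\Mb_g(\alpha)$.

Let $\mathcal{X}$ be an algebraic stack of finite type with affine stabilizers. A morphism $\pi:\mathcal{X}\to M$ is a \emph{good moduli space} \cite{Al} if $\pi_*$ is exact on quasi-coherent sheaves and $\pi_*\OO_{\mathcal{X}}=\OO_M$. Then $\pi$ is surjective, and the stabilizers of closed points are linearly reductive.

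\begin{defn}\label{modular}
The model $\Mb_g(\alpha)$ is \emph{modular} if there exist
\begin{itemize}
\item[-] a stack $\mathcal{X}$ as above, with a good moduli space $\pi:\mathcal{X}\to\Mb_g(\alpha)$;
\item[-] a flat proper family $p:\mathcal{C}\to\mathcal{X}$ of one-dimensional schemes, with a $p$-ample line bundle $\mathcal{H}$;
\item[-] a morphism $\iota:\mathcal{V}_\alpha\to\mathcal{X}$ such that $\pi\circ\iota=\varphi$ and $\iota^*\mathcal{C}$ is the universal curve.
\end{itemize}
\end{defn}

\begin{oss}
The stacks considered in the Hassett--Keel program are open substacks of the stack $\mathcal{U}_g$ of Gorenstein curves with ample dualizing sheaf, and one takes $\mathcal{H}=\omega_p$. For these it suffices to check the last condition outside codimension two.

Indeed, let $T\subset\Mb_g(\alpha)$ be open and affine. Since $\pi^{-1}(T)$ is cohomologically affine and $\mathcal{U}_g$ has affine diagonal, the inclusion $\pi^{-1}(T)\subset\mathcal{U}_g$ is an affine morphism. So the complement of $\pi^{-1}(T)$ in the smooth stack $\varphi^{-1}(T)$ is empty or has pure codimension one.
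\end{oss}

We will use Franchetta's conjecture, proved by Harer and by Arbarello and Cornalba \cite{AC}: the Picard group of the generic curve of genus $g\geq 3$ is generated by the canonical bundle.

\subsection{Families defined by linear systems}

Let $L$ be a line bundle on a smooth projective regular surface $S$. Denote by $U\subset|L|$ the open set of irreducible curves with at most nodes, and by $g$ their arithmetic genus.

\begin{defn}
The pair $(S,L)$ is \emph{admissible} if $L$ is very ample, $A=\omega_S\otimes L$ is ample, and $|L|\setminus U$ has codimension at least two.
\end{defn}

For an admissible pair, $\operatorname{Pic}U=\mathbb{Z}\cdot\OO(1)$ and every regular function on $U$ is constant. A general pencil lies in $U$, and on it
\begin{equation}\label{degrees}
\deg\lambda=\chi(\OO_S)+g-1,\qquad \deg\delta=c_2(S)+L^2+4g-4 .
\end{equation}
The general singular member of a very ample system has exactly one node, if the singular members form a divisor. So the last condition of the definition holds unless $L\sim C_1+C_2$ with $C_1,C_2$ effective and $C_1\cdot C_2=1$.

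\begin{es}\label{exK3}
A K3 surface with $\operatorname{Pic}S=\mathbb{Z}L$ and $L^2=2g-2$ gives an admissible pair. The degrees (\ref{degrees}) are $g+1$ and $6g+18$. Thus $K_{\MM_g}+\alpha\delta$ is trivial on $U$ for $\alpha=\frac{23-g}{6g+18}$.
\end{es}

\begin{es}\label{exscroll}
The pair $S=\PP^1\times\PP^1$, $L=\OO(3,k)$ with $k\geq 3$ is admissible, and $g=2k-2$. The degrees (\ref{degrees}) are $g$ and $7g+6$. Thus $K_{\MM_g}+\alpha\delta$ is trivial on $U$ for $\alpha=\frac{g+12}{7g+6}$.
\end{es}

\section{An obstruction to modularity}

\begin{lem}\label{split}
Suppose that $\Mb_g(\alpha)$ is modular. Let $T\subset\Mb_g(\alpha)$ be open and affine, and let $y\in T$ be a $\CC$-point. For arbitrarily large $n$, the bundle $\EE_n$ has an endomorphism over $\varphi^{-1}(T)$ whose characteristic polynomial is pulled back from $T$ and has two distinct roots at $y$.
\end{lem}

\begin{proof}
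Let $x$ be a closed point of $\pi^{-1}(y)$, let $G$ be its stabilizer and let $C_0$ be the fibre of $p$ over $x$. The stack $\mathcal{X}$ is connected because $\Mb_g(\alpha)$ is, so $\chi(\OO_{C_0})=1-g<0$.

There is a $G$-invariant closed subscheme $\emptyset\neq Z\subsetneq C_0$. If $C_0$ is not reduced, take its reduction. If it is reduced and singular, take its singular locus. If it is smooth, it has components of genus at least two, and we take their Weierstrass points.

For $m\gg0$ the sheaf $\mathcal{E}=p_*\mathcal{H}^m$ is locally free and commutes with base change. Its fibre $\mathcal{E}_x$ has the proper nonzero subrepresentation $H^0(C_0,\II_Z\otimes\mathcal{H}^m)$. Since $G$ is linearly reductive, there is a $G$-equivariant projector $e_x$ onto it.

The residual gerbe $BG$ is closed in $\pi^{-1}(T)$, and taking global sections is exact on $\pi^{-1}(T)$. Hence $e_x$ lifts to an endomorphism $e$ of $\mathcal{E}$ over $\pi^{-1}(T)$. The coefficients of its characteristic polynomial lie in $H^0(\pi^{-1}(T),\OO)=H^0(T,\OO)$. At $y$ its roots are $0$ and $1$.

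By Franchetta's conjecture, $\iota^*\mathcal{H}$ agrees on the generic curve with $\omega^a$, for some $a>0$. The universal curve over $\mathcal{V}_\alpha$ has smooth total space and integral fibres, so the two line bundles differ by a line bundle from the base. Therefore $\End(\iota^*\mathcal{E})\cong\End(\EE_{am})$, and $\iota^*e$ is the required endomorphism.
\end{proof}

\begin{lem}\label{simple}
Let $(S,L)$ be admissible and $n\gg0$. Then every endomorphism of $\EE_n|_U$ is a scalar, and $H^0(U,\End(\EE_n)(-j))=0$ for all $j>0$.
\end{lem}

\begin{proof}
The relative dualizing sheaf of the universal divisor in $S\times|L|$ is the restriction of $A\boxtimes\OO(1)$. For $n\gg0$ the bundles $A^n$ and $A^n\otimes L^{-1}$ have no higher cohomology. Then $\EE_n(-n)|_U$ is the restriction of the vector bundle $\mathcal{F}$ on $|L|$ defined by
$$0\to H^0(A^n\otimes L^{-1})\otimes\OO(-1)\to H^0(A^n)\otimes\OO\to\mathcal{F}\to0 .$$
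An endomorphism of $\mathcal{F}$ over $U$ extends to $|L|$. It induces a linear map $\phi$ of $H^0(\mathcal{F})=H^0(A^n)$, which preserves $u\cdot H^0(A^n\otimes L^{-1})$ for every $u\in H^0(L)$.

As $L$ is very ample, the map $H^0(L\otimes\II_x)\otimes L^{-1}\to\II_x$ is surjective for each $x\in S$. Its kernels form a bounded family. By Serre vanishing, if $n\gg0$ then
$$H^0(L\otimes\II_x)\cdot H^0(A^n\otimes L^{-1})=H^0(A^n\otimes\II_x)\qquad\text{for all }x\in S.$$
So $\phi$ preserves each of these hyperplanes, and evaluation at any point of $S$ is an eigenvector of the transpose of $\phi$. Since $S$ is irreducible, these evaluations lie in a single eigenspace. They span $H^0(A^n)^*$, so $\phi$ is a scalar. As $\mathcal{F}$ is globally generated, this proves the first statement.

Multiplying a section of $\End(\EE_n)(-j)$ by a nonzero form of degree $j$ gives a scalar which vanishes somewhere on $U$. Hence the section is zero.
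\end{proof}

\begin{prop}\label{criterion}
Let $(S,L)$ be admissible. Let $Y$ be a smooth variety, $h:Y\to\MM_g$ a family of irreducible curves, and $D\subset Y$ a nonempty smooth irreducible divisor. Assume that:
\begin{itemize}
\item[(a)] $D$ is a union of subvarieties $U'\cong U$, on each of which $h$ is the family of curves of $|L|$ and $\OO_Y(D)$ restricts to $\OO(-1)$;
\item[(b)] some section $t$ of a positive multiple of $K_{\MM_g}+\alpha\delta$ satisfies $\operatorname{div}(h^*t)=\mu D$, with $\mu\geq0$.
\end{itemize}
Then $\Mb_g(\alpha)$ is not modular.
\end{prop}

\begin{proof}
Let $\mathcal{G}$ be either $\OO_Y$ or $h^*\End(\EE_n)$ with $n\gg0$. We claim that every section of $\mathcal{G}$ over $Y\setminus D$ extends to $Y$. If it had a pole of order $j>0$, its leading term would be a nonzero section of $\mathcal{G}(jD)|_D$. But such a section vanishes on every $U'$, by (a) and Lemma \ref{simple}.

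Let $T\subset\Mb_g(\alpha)$ be the affine open set $\{t\neq0\}$. By (b), $h$ maps $Y\setminus D$ to $\varphi^{-1}(T)$. By the claim, $\varphi\circ h$ extends to a morphism $Y\to T$. Fix one of the subvarieties $U'$. It has only constant functions, so it is mapped to a point $y$.

Suppose that $\Mb_g(\alpha)$ is modular, and take the endomorphism given by Lemma \ref{split} for $y$, with $n$ large. Its pull-back to $Y\setminus D$ extends to $Y$. By density, the characteristic polynomial of the extension is still pulled back from $T$. So its restriction to $U'$ has two distinct eigenvalues, contradicting Lemma \ref{simple}.
\end{proof}

\begin{cor}\label{wall}
Let $(S,L)$ be admissible. Suppose that $K_{\MM_g}+\alpha\delta$ is trivial on $U$, and that some curve of $U$ belongs to $\mathcal{V}_\alpha$. Then $\Mb_g(\alpha)$ is not modular.
\end{cor}

\begin{proof}
A section $t$ which is nonzero at one curve of $U$ is nowhere zero on $U$. Apply Proposition \ref{criterion} to the total space $Y$ of $\OO_U(-1)$ and its zero section $D$, with $\mu=0$.
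\end{proof}

\section{Sections with a prescribed leading term along the trigonal locus}

In this section $(S,L)$ is the pair of Example \ref{exscroll}, with $k\geq5$. Put $E=H^0(A)=H^0(\OO(1,k-2))$. Then $S$ is embedded in $\PP^{g-1}=\PP(E^*)$ as a balanced scroll, and the curves of $|L|$ are canonically embedded. Let $G=PGL(E)$.

Let $\mathrm{Gr}$ be the Grassmannian of quotients of $\Sym^2E$ of dimension $3g-3$, and let $x_0\in\mathrm{Gr}$ be the quotient $H^0(A^2)$. The scroll is cut out by quadrics, so the stabilizer of $x_0$ is $G_0=PGL_2\times PGL_2$. The line bundle $A^2\otimes L^{-1}=\OO(-1,k-4)$ has no cohomology. Hence for every $C\in|L|$ one has
\begin{equation}\label{quadrics}
H^0(\OO_C(2))=H^0(A^2),\qquad H^1(\OO_C(2))=0 .
\end{equation}

The following construction is the one of \cite{CH} and \cite{FJ}. The group $SL_2\times SL_2$ acts irreducibly on $E$, so it lies in no proper parabolic subgroup of $SL(E)$. It fixes a lift of $x_0$ to the Pl\"ucker cone. By Kempf's criterion \cite{Ke}, the $SL(E)$-orbit of this lift is closed. Therefore there is an invariant form $\theta$ with $\theta(x_0)\neq0$, and the orbit $O=G\cdot x_0$ is closed in the affine open set $\mathrm{Gr}_\theta=\{\theta\neq0\}$.

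We may assume that the degree $d$ of $\theta$ is divisible by $g$. Evaluating $\theta$ on the maximal minors of $\Sym^2\EE_1\to\EE_2$ gives a section $t_0$ on $\MM_g$ of
$$d\Big(\det\EE_2-\frac{6g-6}{g}\lambda\Big)=d\Big(\Big(7+\frac6g\Big)\lambda-\delta\Big).$$
By (\ref{quadrics}), $t_0$ is nowhere zero on $U$.

Let $H$ be the component of the Hilbert scheme of $\PP^{g-1}$ which contains the smooth canonical curves. Let $Z\subset H\times\mathrm{Gr}_\theta$ be the closure of the graph of the rational map $C\mapsto H^0(\OO_C(2))$. The projection $\rho:Z\to\mathrm{Gr}_\theta$ is projective and $G$-equivariant. By (\ref{quadrics}), $Z$ coincides with $H$ near $\mathcal{T}=G\cdot|L|$.

\begin{lem}\label{normaltrig}
The variety $\mathcal{T}\cong G\times_{G_0}|L|$ is a connected component of $\rho^{-1}(O)$, and $Z$ is smooth along it. Its normal bundle restricts on $|L|$ to $W\otimes\OO(-1)$, where
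$$W=H^2(T_S\otimes L^{-1})\cong\CC^2\otimes\Sym^{k-4}\CC^2 .$$
\end{lem}

\begin{proof}
The points of $\rho^{-1}(x_0)$ are subschemes of $S$, and $|L|$ is a connected component of the Hilbert scheme of $S$. This gives the first assertion.

Let $N$ be the normal bundle of $S$ in $\PP^{g-1}$. Consider the twisted Euler sequence
$$0\to L^{-1}\to E^*\otimes\omega_S\to T_{\PP^{g-1}}|_S\otimes L^{-1}\to0 .$$
The first two terms have cohomology only in degree two, where the map is dual to the identity of $E$. So the third term has no cohomology, and $H^i(N\otimes L^{-1})=H^{i+1}(T_S\otimes L^{-1})$ for all $i$. Now
$$T_S\otimes L^{-1}=\OO(-1,-k)\oplus\OO(-3,2-k).$$
It follows that the only nonzero cohomology group of $N\otimes L^{-1}$ is $H^1=W$, and that $W$ is as stated.

The untwisted Euler sequence and $H^1(T_S)=H^2(T_S)=0$ show that $H^1(N)=0$, and that the Lie algebra of $G$ surjects onto $H^0(N)$.

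Every $C\in|L|$ is a local complete intersection, with normal sequence
$$0\to L|_C\to N_{C/\PP^{g-1}}\to N|_C\to0 .$$
Both outer terms have vanishing $H^1$, so the Hilbert scheme is smooth at $C$. The normal bundle $\mathcal{N}$ of $|L|$ in $H$ has fibres $H^0(N|_C)$. Since the universal divisor has ideal $L^{-1}\boxtimes\OO(-1)$, there is an exact sequence
$$0\to H^0(N)\otimes\OO\to\mathcal{N}\to W\otimes\OO(-1)\to0 .$$
The subbundle consists of the directions given by the action of $G$, that is, of those tangent to $\mathcal{T}$.
\end{proof}

An element of $W$ is a pair of binary forms of degree $k-4\geq1$. Their resultant is a nonzero $SL_2\times SL_2$-invariant polynomial $R$ on $W$, of degree $j=2k-8$.

\begin{prop}\label{section}
For $n\gg0$ there is a section $t_1$ on $\MM_g$ of
$$nd\Big(\Big(7+\frac6g\Big)\lambda-\delta\Big)-j\lambda$$
with the following property. Its pull-back to the stable locus of $Z$ vanishes to order $gj$ along $\mathcal{T}$, and at every point of $U$ its leading term is a nonzero multiple of $R^g$.
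\end{prop}

\begin{proof}
The determinant of the cohomology of the structure sheaf extends $\lambda$ to a $G$-linearized line bundle on $Z$. By (\ref{degrees}) it restricts to $\OO(g)$ on $|L|$. Let $\mathcal{F}=\lambda^{-j}$ and let $\II$ be the ideal of $\mathcal{T}$. By Lemma \ref{normaltrig},
\begin{equation}\label{graded}
(\II^i\mathcal{F}/\II^{i+1}\mathcal{F})|_{|L|}\cong\Sym^iW^*\otimes\OO(i-gj).
\end{equation}
This isomorphism is $SL_2\times SL_2$-equivariant, since that group has no characters. So $R^g$ defines a $G$-invariant section $\sigma_0$ of $\II^{gj}\mathcal{F}/\II^{gj+1}\mathcal{F}$.

The orbit $O$ is affine, and line bundles on $|L|$ have no $H^1$. Thus (\ref{graded}) gives $H^1(\mathcal{T},\II^i\mathcal{F}/\II^{i+1}\mathcal{F})=0$ for all $i$. Consequently the map
$$\varprojlim H^0(\mathcal{F}/\II^i\mathcal{F})\to H^0(\mathcal{F}/\II^{gj+1}\mathcal{F})$$
is surjective. As $\mathcal{T}$ is a connected component of $\rho^{-1}(O)$, the theorem on formal functions identifies the source with a direct factor of the completion of $H^0(Z,\mathcal{F})$ along $O$. The target is killed by a power of the ideal of $O$. Hence
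$$H^0(Z,\mathcal{F})\to H^0(\mathcal{F}/\II^{gj+1}\mathcal{F})$$
is surjective. Since $G$ is reductive, $\sigma_0$ lifts to an invariant section $\sigma\in H^0(Z,\mathcal{F})$.

The open subset of $Z$ of canonically embedded stable curves is a $G$-torsor over an open substack of $\{t_0\neq0\}\subset\MM_g$. The complement of this substack has codimension at least two. Indeed, $t_0$ vanishes on $\Delta_i$ for $i>0$, because a separating node is a base point of $\omega_C$ and not of $\omega_C^2$. Moreover $\omega_C$ is very ample for smooth non-hyperelliptic curves and for the general curve of $\Delta_0$.

So $\sigma$ descends to a section of $\lambda^{-j}$ over $\{t_0\neq0\}$. For $n\gg0$ the section $t_1=t_0^n\sigma$ extends to $\MM_g$.
\end{proof}

\section{The main theorem}

\begin{teo}\label{main}
The model $\Mb_g(\alpha)$ is not modular in the following cases:
\begin{itemize}
\item[(i)] $3\leq g\leq 23$, $g+1$ is composite and $\alpha=\frac{23-g}{6g+18}$;
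\item[(ii)] $g\geq 8$ is even and $\frac{g+12}{7g+6}-\epsilon_g<\alpha\leq\frac{g+12}{7g+6}$, for some $\epsilon_g>0$.
\end{itemize}
In particular, the canonical model of $\Mb_{23}$ is not modular.
\end{teo}

\begin{proof}
(i) Since $g+1$ is composite, there is a Brill--Noether divisor on $\MM_g$. By \cite{EH} its class is a positive multiple of
$$(g+3)\lambda-\frac{g+1}{6}\delta_0-\sum_{i\geq1}i(g-i)\delta_i .$$
Adding an effective combination of the $\Delta_i$ with $i\geq1$, we obtain a section of a positive multiple of $(6g+18)\lambda-(g+1)\delta$. This class is proportional to $K_{\MM_g}+\alpha\delta$.

Let $(S,L)$ be as in Example \ref{exK3}. By Lazarsfeld's theorem \cite{La}, a smooth curve in $|L|$ has no linear series with negative Brill--Noether number. So it belongs to $\mathcal{V}_\alpha$, and Corollary \ref{wall} applies. For $g=23$ one has $\alpha=0$.

(ii) We use the notation of Section 4. For $\alpha=\frac{g+12}{7g+6}$, apply Corollary \ref{wall}, using the section $t_0$.

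Let $\alpha$ be slightly smaller, so that $s=13/(2-\alpha)$ satisfies
$$7+\frac6g-\frac{j}{nd}<s<7+\frac6g .$$
For suitable positive integers $a,b$, the product $t=t_0^at_1^b$ is a section of a positive multiple of $K_{\MM_g}+\alpha\delta$.

Let $Z^\circ\subset Z$ be the smooth open set of canonically embedded irreducible stable curves, and blow it up along $\mathcal{T}\cap Z^\circ$. By Lemma \ref{normaltrig}, the exceptional divisor $\widetilde D$ is the union of the $G$-translates of the varieties $U\times\{[\xi]\}$, with $[\xi]\in\PP(W)$. On each of them $\OO(\widetilde D)$ restricts to $\OO(-1)$.

By Proposition \ref{section}, the divisor of $t$ on the blow-up is $bgj\widetilde D+D'$, where $D'$ is effective and meets $U\times\PP(W)$ exactly in $U\times\{R=0\}$. Let $Y$ be the complement of $D'$ and let $D=\widetilde D\cap Y$. Then $D$ is the union of the translates of those $U\times\{[\xi]\}$ with $R(\xi)\neq0$. Both assumptions of Proposition \ref{criterion} hold.
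\end{proof}

\begin{oss}
In case (ii) the class $K_{\MM_g}+\alpha\delta$ is a positive combination of $\operatorname{div}(t_1)$ and of the big class $\lambda$. So these models are birational to $\Mb_g$.

The proof of (i) works for every $g$ with $g+1$ composite, if negative values of $\alpha$ are allowed. For large $g$ the corresponding class is big, because the slope of $\Mb_g$ tends to zero \cite{BG}.
\end{oss}

\section{Geometric interpretation of Theorem \ref{main}}

In this section $g\geq13$. Let $\mathfrak{M}_g$ be the smooth stack of integral curves of arithmetic genus $g$ with planar singularities. Let $\mathcal{F}$ be a dense open subset of the moduli space of primitively polarized K3 surfaces $(S,L)$ of genus $g$, on which the following hold:
\begin{itemize}
\item[-] $L$ is very ample, every member of $|L|$ is integral, and $\operatorname{Aut}(S,L)$ is trivial;
\item[-] $H^1(T_S\otimes L^{-1})=0$ (see \cite{Bea} and \cite{Be}, Section 5);
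\item[-] a general $C\in|L|$ has Clifford index at least three \cite{La}.
\end{itemize}
The last condition has two consequences. The ideal of $C$, and hence that of $S\subset\PP^g$ and of all its hyperplane sections, is generated by quadrics whose syzygies are generated by linear ones (\cite{Vo}, \cite{Sc}). Moreover $H^1(\PP^{g-1},\II_C^2(i))=0$ for $i\geq3$ \cite{ABS}.

By Riemann--Roch, $W=H^2(T_S\otimes L^{-1})$ has dimension $2g-22$. Let $\mathcal{P}\to\mathcal{F}$ be the bundle with fibres the complete linear systems $|L|$, and let $c_g:\mathcal{P}\to\mathfrak{M}_g$ be Mukai's map.

\subsection{Mukai's map on a complete linear system}

The map $c_g$ is birational onto its image \cite{CLM}, and the surface can be reconstructed from the curve (see \cite{Fe}). We need a statement at every curve of $|L|$, singular or not. The uniqueness argument below is the one used for smooth curves in \cite{Wa} and \cite{CDS}.

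\begin{lem}\label{corank}
For every $C\in|L|$, the normal bundle $N_C$ of $C$ in $\PP^{g-1}$ satisfies $h^0(N_C(-1))=g+1$ and $h^0(N_C(-2))=0$.
\end{lem}

\begin{proof}
Let $N$ be the normal bundle of $S$ in $\PP^g$. The Euler and normal sequences, together with $H^1(T_S(-1))=0$, give $h^0(N(-1))=g+1$. If $N(-2)$ had a nonzero section, its multiples by linear forms would exhaust $H^0(N(-1))$. This is impossible, since $N(-1)$ is globally generated of rank $g-2$. So $H^0(N(-2))=0$.

Restricting to a general hyperplane and using \cite{ABS}, we see that $H^2(\II_S^2(i))\to H^2(\II_S^2(i+1))$ is injective for $i\geq2$. By Serre vanishing these groups are zero. Since $H^1(\II_S(i))=0$, we get $H^1(N^*(i))=0$. By duality, $H^1(N(-i))=0$ for $i\geq2$. The lemma follows from $N_C=N|_C$.
\end{proof}

\begin{prop}\label{embedding}
The map $c_g:\mathcal{P}\to\mathfrak{M}_g$ is a locally closed immersion. Its normal bundle restricts on $|L|$ to $W\otimes\OO(-1)$.
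\end{prop}

\begin{proof}
For $C\in|L|$ one has $H^0(T_S|_C)=0$, and there are exact sequences
$$0\to H^0(L|_C)\to\operatorname{Ext}^1(\Omega^1_C,\OO_C)\to H^1(T_S|_C)\to H^1(L|_C),$$
$$0\to H^1(T_S)\to H^1(T_S|_C)\to H^2(T_S(-C))\to0 .$$
The composition $H^1(T_S)\to H^1(L|_C)\cong H^2(\OO_S)$ is the cup product with $c_1(L)$. It is surjective, and its kernel is the tangent space of $\mathcal{F}$. So $dc_g$ is injective, with cokernel $H^2(T_S(-C))$. As $C$ varies in $|L|$, these spaces form the bundle $W\otimes\OO(-1)$.

Next we show that $C$ determines $S$. Let $x_0,\dots,x_{g-1}$ be coordinates on $\PP^{g-1}$ and let $z$ be a further variable. Let $q$ be a column whose entries are a basis of the quadrics containing $C$, and let $r$ be the matrix of their linear syzygies. Call \emph{extension datum} a pair $(q_1,q_2)$, made of a column of linear forms and a column of constants, such that
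$$(r+zr_1)(q+zq_1+z^2q_2)=0$$
for some constant matrix $r_1$. Every surface in $\mathcal{F}$ with hyperplane section $C$ is defined by such a datum.

The column $q_1$ defines a section of $N_C(-1)$. The $g$ columns $\partial q/\partial x_i$ are independent, because $C$ is not a cone, and the substitutions $x_i\mapsto x_i+a_iz$ add their linear combinations to $q_1$. Fix a complement to their span, and call the datum \emph{normalized} if $q_1$ lies in it.

By Lemma \ref{corank}, the columns $q_1$ of normalized data lie on a line. Also $q_1$ determines $r_1$, and then it determines $q_2$, since $H^0(N_C(-2))=0$. The zero datum defines a cone. So all nonzero normalized data differ by rescaling $z$, and they all define $S$. It follows that every isomorphism between two curves of $\mathcal{P}$ extends to the polarized surfaces. Being unramified, $c_g$ is therefore a monomorphism.

Finally, consider a family of curves over a discrete valuation ring, with special fibre $C$ and with generic point lifted to $\mathcal{P}$. Lift $q$, $r$ and the complement to the ring. The generic surface gives a nonzero normalized datum over the fraction field. After a finite base change and a rescaling of $z$, it is integral and has nonzero reduction. Then $r_1$ is integral too, so the reduction is a datum, and it defines $S$. Thus the whole family lifts to $\mathcal{P}$.

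By Zariski's main theorem, $\mathcal{P}$ is a dense open substack of a stack $\overline{\mathcal{P}}$ finite over $\mathfrak{M}_g$. The lifting property shows that the image of $\overline{\mathcal{P}}\setminus\mathcal{P}$ is disjoint from $c_g(\mathcal{P})$. Away from this image, $c_g$ is a finite monomorphism, hence a closed immersion.
\end{proof}

In particular, the splitting (\ref{benzo}) holds on every line of $|L|$.

\subsection{The K3 flip}

Fix $(S,L)\in\mathcal{F}$ and a small polydisc $B\subset\mathcal{F}$ around it. The curves of $|L|$ have trivial automorphism groups, so their Kuranishi families glue uniquely along the compact set $|L|$. After shrinking, we obtain a complex manifold $N^-$ containing $\mathcal{P}_B=\mathcal{P}|_B$ as a closed submanifold, and a flat family $f^-:\mathcal{C}^-\to N^-$ which is a universal deformation of each of its fibres. We call it the \emph{universal deformation of the family of curves over $|L|$}. The total space $\mathcal{C}^-$ is smooth, because the singularities of the fibres are planar.

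\begin{teo}\label{flip}
Let $(S,L)$ be a general primitively polarized K3 surface of genus $g\geq 13$, and let $f^-:\mathcal{C}^-\to N^-$ be the universal deformation of the family of curves over $|L|\cong\PP^g$. There is a standard flip $N^-\dashrightarrow N^+$ which replaces $|L|$ by $\PP(W)\cong\PP^{2g-23}$, and $f^-$ is transformed into a proper map of manifolds $f^+:\mathcal{C}^+\to N^+$. For every $[\xi]\in\PP(W)$:
\begin{itemize}
\item[(i)] the fibre of $f^+$ over $[\xi]$ is $S$;
\item[(ii)] along this fibre $df^+$ has kernel $T_S$ and cokernel $L$, and its class in $\operatorname{Ext}^2(L,T_S)=W$ is a nonzero multiple of $\xi$;
\item[(iii)] no flat proper family of curves near $[\xi]$ agrees with $f^+$ outside the flipped locus.
\end{itemize}
\end{teo}

\begin{proof}
Let $\mathcal{S}\to B$ be the family of K3 surfaces, and let $\mathcal{Q}\to B$ be the bundle with fibres $\PP(W)$. Put $V=H^0(L)$ and $M=\ker(V\otimes\OO_S\to L)$. The preimage $\mathcal{C}_B$ of $\mathcal{P}_B$ in $\mathcal{C}^-$ is a $\PP^{g-1}$-bundle over $\mathcal{S}$, which restricts to $\PP(M)$ over $S$.

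Blow up $N^-$ along $\mathcal{P}_B$, and $\mathcal{C}^-$ along $\mathcal{C}_B$. As $f^-$ is flat, the second blow-up is the base change of the first. By Proposition \ref{embedding}, the exceptional divisors are $\mathcal{P}_B\times_B\mathcal{Q}$ and $\mathcal{C}_B\times_B\mathcal{Q}$. Their normal bundles restrict to $\OO(-1)$ on the fibres of the projective bundles
$$\mathcal{P}_B\times_B\mathcal{Q}\to\mathcal{Q},\qquad\mathcal{C}_B\times_B\mathcal{Q}\to\mathcal{S}\times_B\mathcal{Q}.$$
By the theorem of Nakano and Fujiki \cite{FN}, these fibres can be blown down. We obtain manifolds $N^+\supset\mathcal{Q}$ and $\mathcal{C}^+\supset\mathcal{S}\times_B\mathcal{Q}$. Contracted fibres are mapped to contracted fibres, so the family descends to a proper map $f^+$.

(i) The fibre over $[\xi]$ is $S$ as a set. The normal space of $\mathcal{Q}$ at $[\xi]$ is $V$, the normal bundle of $\mathcal{S}\times_B\mathcal{Q}$ along this fibre is $M$, and $df^+$ induces the inclusion $M\to V\otimes\OO_S$. So $df^+$ has kernel $T_S$ and cokernel $L$. In particular the fibre is reduced.

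(ii) Restrict $f^+$ to a slice through $[\xi]$ transversal to $\mathcal{Q}$. This does not change the class of $df^+$. The preimage of the slice is a manifold containing $S$ with normal bundle $M$. Let $\eta\in H^1(T_S\otimes M^*)$ be the class of its normal sequence.

Choose $u\in V$ defining a smooth curve $C$. Evaluation at $u$ gives a morphism from the first to the second of the sequences
$$0\to L^{-1}\to V^*\otimes\OO_S\to M^*\to0,\qquad 0\to L^{-1}\to\OO_S\to\OO_C\to0 .$$
Up to sign, the class of $df^+$ is the coboundary of $\eta$ for the first sequence tensored with $T_S$. By naturality, it is the coboundary of $\eta(u)\in H^1(T_S|_C)$ for the second.

Take a disc in the slice tangent to $u$. Its strict transform meets the exceptional divisor transversally at $([u],[\xi])$. So it carries a family of curves with central fibre $C$, whose Kodaira--Spencer class $\kappa\in H^1(T_C)$ maps to a nonzero multiple of $\xi$ in the normal space $W$. This family maps to the preimage of the slice. Comparing the two normal sequences shows that the image of $\kappa$ in $H^1(T_S|_C)$ is $\eta(u)$. This proves (ii).

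(iii) Let $\OO$ be the local ring of $N^+$ at $[\xi]$. By (i), the derived pull-back of its residue field under $f^+$ has cohomology sheaves $\OO_S$ in degree $0$ and $L^{-1}$ in degree $-1$. The constant function $1$ lifts, so the hypercohomology has dimensions $1$, $g+1$, $1$ in degrees $0$, $1$, $2$. Hence $Rf^+_*\OO_{\mathcal{C}^+}$ is represented at $[\xi]$ by a minimal complex
$$\OO\xrightarrow{\ 0\ }\OO^{\oplus g+1}\xrightarrow{\ v\ }\OO .$$
The cokernel of $v$ is supported on $\mathcal{Q}$, which has codimension $g+1$. So the entries of $v$ form a regular sequence. By the Koszul resolution, $R^1f^+_*\OO_{\mathcal{C}^+}=\ker v$ is reflexive of projective dimension $g-1$.

Suppose that $f':\mathcal{C}'\to N'$ is a flat proper family of curves over a neighbourhood of $[\xi]$, which agrees with $f^+$ outside $\mathcal{Q}$. The cone of $\OO\to Rf'_*\OO_{\mathcal{C}'}$ is a complex of free modules in degrees $0$ and $1$. Its differential is generically injective, hence injective. So $R^1f'_*\OO_{\mathcal{C}'}$ has projective dimension at most one. It is locally free outside a set of codimension at least three, so it is reflexive. It is therefore isomorphic to $\ker v$, which contradicts $g-1>1$.
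\end{proof}

\begin{oss}
The canonical class has degree $g-23$ on the lines of $|L|$, and degree $23-g$ on those of $\PP(W)$. So $N^-\dashrightarrow N^+$ is a $K$-negative flip for $13\leq g\leq22$, a flop for $g=23$,  and the inverse of a flip for $g\geq24$.

In genus $23$ both sides of the flop lie over the canonical model. By (ii), a point of $\PP(W)$ can be viewed as a derived scheme of virtual dimension one. Its underlying scheme is $S$, and its derived structure is recorded by the class $\xi$. This suggests that a modular description of the later steps of the Hassett--Keel program should be sought among derived curves.
\end{oss}

\end{document}
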